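# Secret-key capacity with an eavesdropper is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the eavesdropper has no side information, optimal data-exchange rates and the multiterminal secret-key capacity can be computed in polynomial time. We prove that when she has side information, no algorithm approximates the secret-key capacity of a finite i.i.d. source to within one bit, even for three terminals. The same holds for the minimum leakage of data exchange, the wiretap channel with two legitimate receivers, the three-receiver broadcast channel with degraded message sets, and the Csiszár–Körner entropy characterization problem for three channels. In particular, none of these problems has a computable single-letter solution.

## 1. Introduction

Csiszár and Narayan [1] expressed the multiterminal secret-key capacity through communication for omniscience. Milosavljevic, Pawar, El Rouayheb, Gastpar and Ramchandran [2] computed both in polynomial time. Their eavesdropper sees only the public discussion. The case in which she also observes a correlated source has been open since Maurer [3] and Ahlswede–Csiszár [4]. We show that it has no computable solution.

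Throughout, alphabets are finite, probabilities are rational, sources and channels are memoryless, and logarithms are binary. Rates are defined with vanishing error probability.

**Theorem 1.** For each of the following quantities, no algorithm can read the probability table and output a number within 1 of that quantity.

* **(a)** The secret-key capacity of three terminals, with unlimited interactive public discussion, against an eavesdropper with side information.
* **(b)** The minimum leakage rate $\frac1nI(F;X^n|Z^n)$ of a discussion $F$ after which three users all know $X^n$. The users hold $P$, $Q$ and $X=(P,Q)$, where $P,Q$ are independent uniform packets, and the eavesdropper holds $Z$.
* **(c)** The secrecy capacity of a wiretap channel with one message, two legitimate receivers and one eavesdropper.
* **(d)** For a given rational $\lambda$, the maximum of $\lambda R_0+R_1$ for a three-receiver broadcast channel in which all receivers want message $M_0$ and two of them also want $M_1$.
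* **(e)** For a source $(X,Y_1,Y_2,Y_3)$, the supremum over $n$ and functions $F$ of $X^n$ of
$$\tfrac1n\big[\tfrac12H(Y_1^n|F)+\tfrac12H(Y_2^n|F)-H(Y_3^n|F)\big].$$

Moreover, no algorithm can list converse bounds that are always valid and eventually come within 1 of the true value.

Part (a) holds for both weak and strong secrecy. It also holds when one terminal is only a helper.

**Best previous results.** For (a) and (b), general bounds and solutions of special cases are known [1, 5, 6]. With one receiver or channel fewer, (c), (d) and (e) have single-letter solutions ([7], [8] and [9, Ch. 15], respectively), so these three parts are sharp. Partial results for the cases treated here are in [9–11]. Particular single-letter inner bounds are known to be suboptimal [12, 13], but that does not exclude other formulas. The general question of single-letterization was raised by Körner [14].

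Capacity is uncomputable for channels with memory [15]. Exact solvability of network coding [16] and membership in the almost entropic cone [17] are undecidable. These last two results concern exact feasibility with unboundedly many variables, and they do not exclude approximation. To my knowledge, Theorem 1 gives the first memoryless problems whose optimal rates cannot be approximated. It is consistent with Li's first-order characterizations [18], which give no algorithm.

Our alphabets grow with the instance. The two-terminal case of (a) remains open.

**Method.** We build a source for which the essentially optimal discussion matches the bits of $P^n$ with the bits of $Q^n$ and announces the sum of each matched pair. The main technical step shows that no other code does appreciably better (§3). A matching encodes permutations of the $n$ time indices, and the eavesdropper's channel can test these permutations (§4). The optimal value of such a test is uncomputable by the work of Bowen, Chapman, Lubotzky and Vidick on the Aldous–Lyons conjecture [19, 20], which builds on MIP\*=RE [21]. Section 5 transfers this to the five problems.

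## 2. The core problem

A *parity channel* $W$ has input $X=(P,Q)\in\mathbb F_2^k\times\mathbb F_2^k$ and output $Z=(T,TX)$, where $T$ is a random binary matrix independent of $X$. Define
$$\Lambda(W)=\sup_n\frac1n\max_{\text{law of }X^n}\Big[\tfrac12H(P^n)+\tfrac12H(Q^n)-I(X^n;Z^n)\Big].$$
For every Markov chain $F-X^n-Z^n$ we then have
$$\tfrac12H(P^n|F)+\tfrac12H(Q^n|F)-I(X^n;Z^n|F)\le n\Lambda. \tag{1}$$

A *matching* $\sigma$ is a bijection from the $nk$ bit positions of $P^n$ to those of $Q^n$. Let $F_\sigma$ list the sums of the matched bits. For uniform $X^n$, put
$$d(\sigma)=H(X^n|F_\sigma,Z^n),\qquad \nu(W)=\sup_{n,\sigma}d(\sigma)/n .$$
Thus $d(\sigma)$ is the expected dimension of the space of vectors on which $F_\sigma$ and all observed parities vanish. By (1), $\nu\le\Lambda$. Write $\omega=2\log(4k+3)+4$.

**Theorem 2.** An algorithm turns any Turing machine into a parity channel $W$ and a rational $\alpha$ such that:

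* if the machine halts, then $\nu(W)\ge\alpha+\omega+6$;
* otherwise, $\Lambda(W)\le\alpha$.

## 3. Matchings are almost optimal

Let $\mathcal P,\mathcal Q$ be disjoint sets of size $N$, and let $S$ be a uniformly random subset of $\mathcal P\cup\mathcal Q$. Let $L$ be a random list of subsets of $\mathcal P\cup\mathcal Q$. Assume that, given any value of $S$, each index belongs to some member of $L$ with probability at most $\theta$.

Let $X=(P,Q)$ be a binary vector indexed by $\mathcal P\cup\mathcal Q$ and independent of $(S,L)$. The observation is $Y=(S,L,X_S,X_L)$, where $X_L$ lists the parities of $X$ on the members of $L$. For a bijection $\sigma:\mathcal P\to\mathcal Q$, define $d(\sigma)$ as in §2, with $Y$ in place of $Z^n$.

**Theorem 3.** There is an absolute constant $c>0$ with the following property. If $0<\varepsilon\le\frac12$ and $\theta\log^2(2/\varepsilon)\le c$, then every law of $X$ satisfies
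$$\tfrac12H(P)+\tfrac12H(Q)-I(X;Y)\le\max_\sigma d(\sigma)+\varepsilon N .$$

**Proof.** In this section $O(\cdot)$ and $\lesssim$ hide absolute constants, and bits take values $\pm1$. Put $\ell=\log(2/\varepsilon)$ and $\Omega=(S,X_S)$.

Let $h(m)$ be the entropy of a bit with mean $m$. Set $\psi=1-h$ and $\delta(m)=m^2-\psi(m)$. The power series of $\psi$ in $m^2$ has positive coefficients that sum to 1, and the first is $1/(2\ln2)$. Hence
$$\psi(m)\ge m^2/2,\qquad \delta(m)\ge m^2(1-m^2)/4. \tag{2}$$

Consider a random ternary string of length at most $2N$ with $s$ nonzero letters in expectation. Comparison with the product law $(1-\varepsilon,\varepsilon/2,\varepsilon/2)$ bounds its entropy by
$$\ell s+4\varepsilon N. \tag{3}$$

For a fixed set $A$, let $m_i(A)=\mathbb E[X_i|X_{A\setminus\{i\}}]$, which is a function of $X$. Since $m_i(S)$ does not depend on whether $i\in S$, restricting a sum of such terms to $i\notin S$ halves its expectation. Estimates proved for $\mathcal P$ in Steps 1 and 2 hold for $\mathcal Q$ by symmetry.

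### Step 1: The entropy profile

Let $f(p,q)=H(X_{A\cup B}|A,B)$, where $A\subseteq\mathcal P$ and $B\subseteq\mathcal Q$ contain each index independently with probabilities $p$ and $q$. Then
$$\partial_pf=\sum_{i\in\mathcal P}\mathbb E\,h(m_i(A\cup B)).$$
This is nonincreasing in $p$, so $f$ is concave in $p$, and likewise in $q$. Therefore
$$f(p,q)\ge pq\,H(X)+p(1-q)H(P)+(1-p)q\,H(Q). \tag{4}$$

Put $D=2N-H(P)-H(Q)$ and $G=f(\frac12,\frac12)-\frac34N+\frac12D$. By (4), $G\ge D/8\ge0$. The quantity to be bounded is
$$\tfrac12H(P)+\tfrac12H(Q)-I(X;Y)=N/4-G-H(X_L|\Omega,L). \tag{5}$$

By (4), the separately concave function $f-(p+q-pq)N+D$ is nonnegative on the unit square. It is at most $5G$ at the centre. It is therefore $O(G)$ everywhere, and so are its partial derivatives on $[\frac14,\frac34]^2$. Writing $S_p$ for a random subset of $\mathcal P\cup\mathcal Q$ of density $p$, we get
$$f(p,q)=(p+q-pq)N+O(G), \tag{6}$$
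$$\sum_{i\in\mathcal P}\mathbb E\,\psi(m_i(S_p))=pN+O(G)\qquad(\tfrac14\le p\le\tfrac34). \tag{7}$$
Since $H(P|\Omega)=f(1,\frac12)-f(\frac12,\frac12)$, these also give
$$\sum_{i\in\mathcal P}H(X_i|\Omega)-H(P|\Omega)=O(G). \tag{8}$$

### Step 2: Most bits are either determined or unbiased

Let $A=S\cap\mathcal P$ and
$$\Xi=(S,X_A),\qquad U=X_{\mathcal Q\cap S},\qquad U'=X_{\mathcal Q\setminus S}.$$
Define vectors $x=X_{\mathcal P\setminus A}$, $a=\mathbb E[x|\Xi,U]$ and $b=\mathbb E[x|\Xi,U']$. Thus $a_i=m_i(S)$ and $b_i=m_i(S\triangle\mathcal Q)$. By (6),
$$H(x|\Xi)=N/2-O(G),\qquad I(U;U'|\Xi)=O(G).$$

*Claim.* If $I(U;R|\Xi)=O(G)$ and the vector $v$ is a function of $(\Xi,R)$, then $\mathbb E\langle a,v\rangle\lesssim(G\,\mathbb E\|v\|^2)^{1/2}$. The same holds with $(b,U')$ in place of $(a,U)$.

To prove it, draw $\tilde x$ from the law of $x$ given $(\Xi,U)$, conditionally independently of $R$. Then $\mathbb E\langle a,v\rangle=\mathbb E\langle\mathbb E[\tilde x|\Xi,R],v\rangle$. By (2), subadditivity and data processing,
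$$\tfrac12\mathbb E\|\mathbb E[\tilde x|\Xi,R]\|^2\le N/2-H(\tilde x|\Xi,R)\le O(G)+I(U;R|\Xi).$$
Cauchy–Schwarz proves the claim.

Now set $e_i=(x_i-a_i-b_i)^2+\delta(a_i)+\delta(b_i)$ and $\mathcal E=\mathbb E\sum_ie_i$. Expand the square and use (7), together with $\mathbb E\langle x,a\rangle=\mathbb E\|a\|^2$ and its analogue for $b$. This gives
$$\mathcal E=2\mathbb E\langle a,b\rangle+O(G). \tag{9}$$

Round $a_i,b_i$ to $\hat a_i,\hat b_i\in\{0,\pm1\}$, breaking ties towards 0. By (2), both $(a_i-\hat a_i)^2$ and $|a_i^2-\hat a_i^2|$ are $O(\delta(a_i))$, and likewise for $b_i$. If $\hat a_i^2=\hat b_i^2$, then $x_i-\hat a_i-\hat b_i$ is odd, so $e_i\gtrsim1$. In every case, therefore,
$$\mathbf 1[\hat a_i^2=\hat b_i^2]+a_i^2b_i^2+(1-a_i^2)(1-b_i^2)\lesssim e_i. \tag{10}$$

We next use the copy construction of Zhang and Yeung [22]. Let $\tilde U$ be a conditionally independent copy of $U$ given $(\Xi,U')$, and let $\tilde a$ be the corresponding copy of $a$. Then
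$$I(U;U',\tilde U|\Xi)=I(U;U'|\Xi),\qquad I(U';U,\tilde U|\Xi)\le2I(U;U'|\Xi).$$
So the claim applies to both sums in
$$\langle a,b\rangle=\sum_i a_i\cdot\tilde a_i^2b_i+\sum_i b_i\cdot(1-\tilde a_i^2)a_i .$$
The squared coordinates of the two test vectors are at most $\tilde a_i^2b_i^2$ and $(1-\tilde a_i^2)(1-b_i^2)+a_i^2b_i^2$, respectively. Since $(\tilde a,b)$ has the law of $(a,b)$, (10) bounds both expected squared norms by $O(\mathcal E)$. Thus (9) gives $\mathcal E\lesssim\sqrt{G\mathcal E}+G$, and hence $\mathcal E=O(G)$.

Let $\phi_i(S)=\mathbf 1[|m_i(S)|>\frac12]$. Call $i$ *sharp at* $S$ if $|m_i(S)-\phi_i(S)X_i|\le0.01$. A bit of mean $m$ differs from the sign of $m$ with probability $(1-|m|)/2$. So (2), (10) and $\mathcal E=O(G)$ give
$$\sum_{i\in\mathcal P}\Big(\Pr[i\text{ not sharp at }S]+\mathbb E|\phi_i(S)-\psi(m_i(S))|+\Pr[\phi_i(S)=\phi_i(S\triangle\mathcal Q)]\Big)=O(G). \tag{11}$$
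In particular, $\sum_{i\in\mathcal P}\mathbb E\phi_i(S)=N/2+O(G)$.

### Step 3: Most bits have a partner

Obtain $S'$ from $S$ by resampling each membership independently with probability $\frac12$. Then $S\cup S'$ has density $\frac58$. By concavity of $h$,
$$\mathbb E[\phi_i(S)h(m_i(S\cup S'))]\le\mathbb E[\phi_i(S)h(m_i(S))].$$
By (11), the right sides sum to $O(G)$. The same is true for $S'$. Also,
$$\max(\phi_i(S),\phi_i(S'))\le\psi(m_i(S\cup S'))+(\phi_i(S)+\phi_i(S'))\,h(m_i(S\cup S')).$$
By (7), these maxima have expected sum at most $\frac58N+O(G)$. For $\Phi_i=2\phi_i-1$, this says
$$\sum_{i\in\mathcal P}\mathbb E[\Phi_i(S)\Phi_i(S')]\ge N/2-O(G).$$

Fix $X$ and regard $\Phi_i$ as a Boolean function of $S$. Let $w_0,w_1,w_{\ge2}$ be its Fourier weights at levels $0$, $1$ and at least $2$. Then
$$\mathbb E[\Phi_i(S)\Phi_i(S')\,|\,X]\le\tfrac12+\tfrac12w_0-\tfrac14w_{\ge2},\qquad w_0\le\Pr[\phi_i(S)=\phi_i(S\triangle\mathcal Q)\,|\,X].$$
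Hence the numbers $1-w_1$ have expected sum $O(G)$ over $i\in\mathcal P$.

The Friedgut–Kalai–Naor theorem [23] says that a $\pm1$-valued function on the cube differs from some coordinate, or its negative, on an $O(1-w_1)$ fraction of inputs. By the last term of (11), that coordinate lies in $\mathcal P$ for only $O(G)$ indices $i$ in expectation. We can therefore choose $j_i=j_i(X)\in\mathcal Q$ such that
$$\sum_{i\in\mathcal P}\Pr[\phi_i(S)=\phi_i(S\triangle\{j_i\})]=O(G).$$

Call $i$ *regular* if it is sharp at both $S$ and $S\triangle\{j_i\}$, and $\phi_i$ differs on these two sets. Given $X$, the two sets have the same law. So the expected number of irregular indices is $O(G)$.

### Step 4: Partners are rarely shared by many bits

Let $K$ be a large constant multiple of $\ell$. Let $J_0=J_0(X)$ consist of those $j$ that equal $j_i$ for more than $K$ indices $i$. Put
$$\mu=\mathbb E\#\{i:j_i\in J_0\},\qquad V_0=(J_0,X_{J_0}).$$
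By (3), $H(V_0)\le\ell\mu/K+4\varepsilon N$.

Define $m_i^+$ like $m_i$, but conditioning also on $V_0$. Pinsker's inequality and (8) give
$$\sum_{i\in\mathcal P}\mathbb E(m_i^+(S)-m_i(S))^2\lesssim\sum_{i\in\mathcal P}I(X_i;V_0|\Omega)\le O(G)+H(V_0).$$
If $j_i\in J_0$, toggling $j_i$ does not change $m_i^+$. If $i$ is regular, it changes $m_i$ by at least $0.98$. Hence $\mu\lesssim G+\ell\mu/K+\varepsilon N$, and the choice of $K$ gives $\mu\lesssim G+\varepsilon N$.

Put $\Gamma=\ell G+\varepsilon N$. By (11) for $\mathcal Q$, the expected number of $i$ for which $j_i$ is not sharp at $S$ is at most $\mu+O(KG)=O(\Gamma)$.

### Step 5: The observer can identify the hidden pairs

Suppose that $i$ is regular, $j=j_i$ is sharp at $S$, and $i,j\notin S$. The actual value of $X_j$ has conditional probability $\pi\ge0.495$ given $\Omega$. With $u=m_i(S\cup\{j\})$, we have
$$m_i(S)=\pi u+(1-\pi)u'\quad\text{for some }u'\in[-1,1].$$
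This rules out $|u|\le0.01$ together with $|m_i(S)|\ge0.99$. Regularity therefore gives $|m_i(S)|\le0.01$ and $uX_i\ge0.99$. Consequently
$$X_iX_j\,\mathbb E[X_iX_j|\Omega]=X_i(2\pi u-m_i(S))>0.9, \tag{12}$$
where $j$ is treated as a fixed index inside the conditional expectation.

Define a graph depending only on $\Omega$. Join unobserved $i\in\mathcal P$ and $j\in\mathcal Q$ if $|m_i(S)|\le0.01$ and $|\mathbb E[X_iX_j|\Omega]|\ge0.9$. Call the edge *correct* if $X_iX_j$ has the sign of $\mathbb E[X_iX_j|\Omega]$.

Given $\Omega$, every nonisolated vertex has mean at most $0.11$ in absolute value. Two vertices with a common neighbour agree, up to a fixed sign, with probability at least $0.9$. Their mutual information therefore exceeds $\frac12$. Apply the chain rule along a spanning tree of the common-neighbour relation on each side of each component. By (8), components with more than two vertices contain $O(G)$ vertices in expectation.

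Let $M=M(\Omega)$ be the set of single-edge components. By (12), for all but $O(\Gamma)$ indices $i$ in expectation,
$$i,j_i\notin S\quad\Longrightarrow\quad(i,j_i)\text{ is a correct edge of }M. \tag{13}$$

Given $X$, if $r$ indices have the same partner, then at least $(r-1)/8$ of them violate (13) in expectation. Changing $O(\Gamma)$ partners in expectation therefore produces a bijection $\sigma=\sigma(X)$. Crucially, $\sigma$ is independent of $(S,L)$.

Let $M^*$ be the set of pairs of $\sigma$ with both ends outside $S$. Then $\mathbb E|M^*|=N/4$, and in expectation all but $O(\Gamma)$ of these pairs are correct edges of $M$. Every vertex of $M$ lies in $\mathcal U=\{v\notin S:\phi_v(S)=0\}$, and $\mathbb E|\mathcal U|=N/2+O(G)$. It follows that each of the following has expected size $O(\Gamma)$:

* $M\triangle M^*$;
* the set of incorrect edges of $M$;
* the part of $\mathcal U$ not covered by $M$.

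### Step 6: The extra parities

Let $V$ flag the incorrect edges of $M$. Let it also flag the unobserved indices $v$ outside $M$ for which $X_v\ne\operatorname{sign}m_v(S)$, with $\operatorname{sign}0=1$. There are $O(\Gamma)$ flags in expectation, so $H(V|\Omega)=O(\ell\Gamma)$ by (3).

Let $\xi=(X_i)_{(i,j)\in M}$. Given $(\Omega,V)$, the two ends of an edge $e\in M$ equal $\xi_e$ up to known signs, and all other bits are known. By (6), $H(X|\Omega)=N/4+O(G)$. Hence
$$\mathbb E|M|-H(\xi|\Omega,V)=O(\ell\Gamma).$$

Let $M_L\subseteq M$ be the set of edges touched by $L$. Given $(S,X)$, each edge is touched with probability at most $2\theta$. For fixed values of $(\Omega,V,L)$, the chain rule gives
$$|M_L|-H(\xi_{M_L})\le\sum_{e\in M_L}\big(1-H(\xi_e|\xi_{<e})\big).$$
The expected entropy deficit of $\xi_{M_L}$ is thus $O(\theta\ell\Gamma)$.

Let $\operatorname{rk}(L,M)$ be the rank of the parities in $L$ as linear forms with one variable for each edge of $M$. A linear image has entropy at least its rank minus the deficit of its input. Passing from $M$ to $M^*$ changes the rank by at most the number of touched edges in $M\triangle M^*$. Therefore
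$$H(X_L|\Omega,L)\ge\mathbb E\operatorname{rk}(L,M^*)-O(\theta\ell\Gamma).$$

By independence, $\mathbb E[|M^*|-\operatorname{rk}(L,M^*)]=\mathbb E\,d(\sigma(X))$. So (5) is at most
$$\max_\sigma d(\sigma)-G+O(\theta\ell^2)G+O(\theta\ell)\,\varepsilon N .$$
A sufficiently small $c$ completes the proof. ∎

## 4. Proof of Theorem 2

A *subgroup test*, after averaging its challenges, consists of a finite set $\mathcal K$ of words in a free group and a rational function $D:\{0,1\}^{\mathcal K}\to[0,1]$. Its *sofic value* is the supremum of
$$\frac1n\sum_{t=1}^nD\big((\mathbf 1[\pi(w)t=t])_{w\in\mathcal K}\big)$$
over all $n$ and all actions $\pi$ of the free group on $[n]$.

**Theorem** ([19, Theorem 7.4, Corollary 7.5 and its proof], [20]). An algorithm turns any Turing machine into a subgroup test and a rational $\zeta>0$. The sofic value is 1 if the machine halts, and at most $1-\zeta$ otherwise.

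Fix such a test. In this section the constants in $O(\cdot)$ are computable from the test, and $\eta>0$ is a small rational.

### The channel

Introduce a *type* for each generator $s$, and a type $[w]$ for each suffix $w$ of a word in $\mathcal K$, including the empty suffix. Add two types $z,z'$. For each nonempty suffix $w=s^ew'$, with $e=\pm1$, add two types $s_w,z_w$. Number the types $1,\dots,k$.

Form the following cyclically ordered triangles, whose vertices carry exponents:
$$\big(([\emptyset],1),(z,0),(z',0)\big),\qquad\big(([w'],1),(s_w,e),([w],-1)\big),\qquad\big((s,1),(s_w,-1),(z_w,0)\big).$$
They are edge-disjoint, and their union, the *type graph*, has no other triangle.

A type $a$ has input bits $P^a$ and $Q^a$. Within a triangle, its (entry, exit) bits are $(P^a,Q^a)$, $(Q^a,P^a)$ or $(P^a,P^a)$, according as its exponent is $1$, $-1$ or $0$. The *link* of an edge $a\to b$ is the sum of the exit bit of $a$ and the entry bit of $b$.

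At each time the channel reveals four layers of observations. Choices are independent except where stated.

* **Layer 0.** Each input bit is revealed with probability $\frac12$.
* **Layer 1.** Each of $P^a,Q^a$ is revealed with probability $a\eta$.
* **Layer 2.** Each link is revealed with probability $\eta^3$.
* **Layer 3.** If layer 0 revealed nothing at this time, then with probability $\eta^{10}$ the channel reveals $\sum_{w\in\mathcal K}P^{[w]}+\sum_{w\in\mathcal L}Q^{[w]}$. Here $\mathcal L\subseteq\mathcal K$ has a distribution $(c_{\mathcal L})$ chosen below.

We compute $d(\sigma)$ by imposing the layers in order.

### Layers 0 and 1 enforce types

A matched pair of types $a,b$ stays hidden with probability $\frac14(1-a\eta)(1-b\eta)$. With $u_a=\frac14(1-a\eta)^2$, the expected dimension after these layers is
$$n\sum_au_a-\frac{\eta^2}8\sum_{\text{pairs}}(a-b)^2.$$
If $m$ pairs join different types, rematching their ends within types gains at least $\eta^2m/8$. It changes the expected rank of layers 2 and 3 by only $O(\eta^3m)$, because these layers touch a given pair with probability $O(\eta^3)$.

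For small $\eta$, an optimal matching therefore pairs $P^a_t$ with $Q^a_{\sigma_at}$, for some permutations $\sigma_a$ of $[n]$. From now on we consider only such matchings.

### Layer 2 enforces relations

Form the graph whose vertices are the matched pairs and whose edges are the links at all times. It is an $n$-fold cover of the type graph. A triangle $((a,e_a),(b,e_b),(c,e_c))$ has one closed lift for each fixed point of $\sigma_c^{e_c}\sigma_b^{e_b}\sigma_a^{e_a}$. Let $m(\sigma)$ be the total number of non-fixed points of these permutations.

After layer 2, the dimension is the number of components, under the revealed links, all of whose vertices are hidden. For an edge set $E$, let
$$\kappa(E)=\sum_C\prod_{v\in C}u_{\operatorname{type}(v)},\qquad \hat\kappa(E)=\sum_{E'\subseteq E}(-1)^{|E\setminus E'|}\kappa(E'),$$
where $C$ runs over the components of the spanning subgraph with edge set $E$. By Möbius inversion, the expected dimension is $\sum_E\eta^{3|E|}\hat\kappa(E)$.

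For nonempty $E$, the coefficient $\hat\kappa(E)$ vanishes unless $E$ is connected, and it depends only on the typed graph $E$. There are at most $n\,O(1)^r$ connected sets of $r$ edges, each with $|\hat\kappa|\le2^r(r+1)$. Sets of four or more edges thus contribute $O(\eta^{12}n)$.

The remaining connected sets are stars, three-edge paths and triangles. Each star and each nonbacktracking three-step walk in the type graph has exactly $n$ lifts. So the only dependence on $\sigma$ is that each missing closed triangle is replaced by three paths.

With all weights equal to $u$, a triangle has $\hat\kappa=3u^2-2u^3$ and a three-edge path has $\hat\kappa=u^2(1-u)^2$. The replacement loses $4u^3-3u^4$, which equals $13/256$ at $u=\frac14$. The expected dimension after layer 2 is therefore
$$\alpha_1n-\big(\tfrac{13}{256}+O(\eta)\big)\eta^9m(\sigma)+O(\eta^{12}n),$$
where $\alpha_1$ is a rational computable from the test and $\eta$.

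### Layer 3 evaluates the test

Put $f_w(t)=\mathbf 1[\sigma_{[w]}t=t]$. Condition on layer 3 choosing $\mathcal L$ at time $t$. Except with probability $O(\eta)$, no other observation from layers 1–3 touches a pair with an end at time $t$. In that case the new equation is redundant exactly when both of the following hold:

* For each $w\in\mathcal L$, either $f_w(t)=1$ or layer 0 revealed the partners of both $P^{[w]}_t$ and $Q^{[w]}_t$.
* For each $w\in\mathcal K\setminus\mathcal L$, we have $f_w(t)=0$ and layer 0 revealed the partner of $P^{[w]}_t$.

Up to $O(\eta)$, the probability of redundancy is thus
$$p_{\mathcal L}(f)=\prod_{w\in\mathcal L}\frac{1+3f_w}4\prod_{w\in\mathcal K\setminus\mathcal L}\frac{1-f_w}2 .$$

These products form a basis of the functions on $\{0,1\}^{\mathcal K}$. The constant function 1 has strictly positive coefficients in this basis, because $\frac{1+3f}4+\frac32\cdot\frac{1-f}2=1$. So does $1+\gamma D$ for small $\gamma>0$. After normalizing, we obtain a rational distribution $(c_{\mathcal L})$ with
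$$\sum_{\mathcal L} c_{\mathcal L}p_{\mathcal L}=c_0+c_1D,\qquad c_1>0.$$
With $\beta=4^{-k}c_1$ and a computable rational $\alpha_2$, we conclude that
$$d(\sigma)=\alpha_2n-\big(\tfrac{13}{256}+O(\eta)\big)\eta^9m(\sigma)+\beta\eta^{10}\sum_tD(f(t))+O(\eta^{11}n). \tag{14}$$

### Conclusion

Every action $\pi$ gives a matching with $\sigma_{[w]}=\pi(w)$ and $m(\sigma)=0$. Conversely, given $\sigma$, define $\pi(s)=\sigma_s$. By induction on length, $\sigma_{[w]}$ and $\pi(w)$ differ at $O(m(\sigma))$ points. For small $\eta$, the penalty in (14) exceeds any gain from these points. Hence
$$\nu(W)=\alpha_2+\beta\eta^{10}\cdot(\text{sofic value})+O(\eta^{11}).$$

For small $\eta$, Theorem 3 applies with $N=nk$, $\theta=O(\eta)$ and $\varepsilon=\eta^{11}$. It gives $\Lambda(W)\le\nu(W)+k\eta^{11}$. We can therefore compute $\eta$, $\alpha$ and $\Delta>0$ such that $\nu\ge\alpha+\Delta$ if the machine halts, and $\Lambda\le\alpha$ otherwise.

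Finally, $r$ parallel copies of $W$ satisfy $\nu(W^r)\ge r\nu(W)$ and $\Lambda(W^r)\le r\Lambda(W)$. The gap grows linearly in $r$, while $\omega$ grows logarithmically. Taking $r$ large proves Theorem 2. ∎

## 5. Proof of Theorem 1

For each problem we construct, from a parity channel $W$, an instance whose value lies in
$$[\,c_W+\nu-1,\ \ c_W+\Lambda+\omega\,], \tag{15}$$
where $c_W$ is a real number computable from $W$. For (b), the value is the negative of the leakage.

This suffices. By Theorem 2, the value is at least $c_W+\alpha+\omega+5$ if the machine halts, and at most $c_W+\alpha+\omega$ otherwise. An approximation within 1 would decide halting. A list of converse bounds coming within 1 would make non-halting recursively enumerable.

Write $X_1=P$ and $X_2=Q$. Outside the two lemmas, we omit the superscript $n$ on blocks.

### 5.1 Parts (e) and (b)

Let $X$ be uniform. For (e), take $(Y_1,Y_2,Y_3)=(P,Q,Z)$. Inequality (1) and the choice $F=F_\sigma$ give (15) with $c_W=-H(T)$.

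For (b), the third user can announce $F_\sigma$. Everyone then knows $X$, and $H(X|F,Z)=d(\sigma)$.

For the converse, take any protocol. Given a user's observation and $F$, the user's private randomness is independent of $X$. Fano's inequality therefore gives $H(X|F)\le H(X_j|F)+o(n)$ for $j=1,2$. By (1),
$$H(X|F,Z)=H(X|F)-I(X;Z|F)\le n\Lambda+o(n).$$
The leakage is $H(X|Z)-H(X|F,Z)$, so (15) follows.

### 5.2 Two hashing lemmas

Key agreement need not pass through omniscience. We will add hashes that make it unprofitable to leave part of $X$ undecoded. Both lemmas are in the spirit of leftover hashing [24], and both tensorize by the Csiszár–Körner telescoping identity [9].

Let $b=2k$ and $\rho=b2^b$. There are $2^\rho$ functions $\mathbb F_2^b\to\mathbb F_2^b$.

**Lemma 4.** Let $A_t=(X_t,B_t)\in\mathbb F_2^b\times\mathbb F_2^b$, functions $r_t:\mathbb F_2^b\to\mathbb F_2^b$, and $U$ have any joint law. Put $Y_t=(r_t,B_t+r_t(X_t))$ and $\varphi=\rho-\frac1nH(r^n|A^n,U)$. Then
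$$I(A^n;Y^n|U)\ge H(X^n|U)-n\big[\log(\varphi+3)+\log(b+1)+2\big].$$

*Proof.* First take $n=1$ and constant $U$. Let $p$ be the law of $A$, and define the level $l(a)=\min(b,\lfloor\log1/p(a)\rfloor)$. Let $\tau$ be the total $p$-mass of the points that are consistent with $Y$ and have the same level as $A$. Then
$$I(A;Y)+\log(b+1)\ge I(A;Y,l(A))\ge\mathbb E\log(1/\tau).$$

Fix $A=(x,\beta)$, and suppose temporarily that $r$ is uniform. The other consistent points are $(x',\beta+r(x)+r(x'))$ for $x'\ne x$, and their second coordinates are independent and uniform. So $2^{l(A)}\tau$ is at most 1 plus a sum of independent $[0,1]$-valued variables of total mean at most 1. Hence $\mathbb E\exp(2^{l(A)}\tau)\le e^3$.

Under the true law, the Gibbs variational inequality now gives $\mathbb E[2^{l(A)}\tau]\le\varphi+3$. By Jensen's inequality,
$$\mathbb E\log(1/\tau)\ge\mathbb E\,l(A)-\log(\varphi+3).$$
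Jensen's inequality also gives
$$\mathbb E\,l(A)\ge-\mathbb E\log\big(p_X(X)+2^{-b}\big)-1\ge H(X)-2 .$$
This proves the case $n=1$.

In general, let $U_t=(U,Y^{t-1},X_{t+1}^n)$. Then
$$H(X^n|U)-H(Y^n|U)=\sum_t[H(X_t|U_t)-H(Y_t|U_t)],$$
$$H(Y^n|A^n,U)\le\sum_tH(Y_t|A_t,U_t).$$
Adding these bounds $H(X^n|U)-I(A^n;Y^n|U)$ by $\sum_t[H(X_t|U_t)-I(A_t;Y_t|U_t)]$. The second display also shows that the deficits $\rho-H(r_t|A_t,U_t)$ average to at most $\varphi$. Apply the case $n=1$ given each value of $U_t$, and use concavity of the logarithm. ∎

**Lemma 5.** Let $C_t,r_t$ lie in a finite field $\mathbb F$. Let the $g_t$ be i.i.d. uniform on $\mathbb F\setminus\{0\}$ and independent of $(C^n,r^n,U)$. Then
$$H\big((C_t+g_tr_t)_{t\le n}\,\big|\,g^n,U\big)\ge H(C^n|U)-2n .$$

*Proof.* Two distinct pairs $(C,r)$ give the same value of $C+gr$ for at most one $g$. For $n=1$ and constant $U$, two applications of Jensen's inequality give
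$$H(C+gr|g)\ge-\mathbb E\log\big(p_C(C)+2/|\mathbb F|\big)\ge H(C)-\log3 .$$
Now telescope, conditioning at time $t$ on $U$, $(g_i,C_i+g_ir_i)_{i<t}$ and $C_{t+1}^n$. ∎

### 5.3 Part (a)

Take independent uniform variables $X,B\in\mathbb F_2^b$, functions $r_1,r_2:\mathbb F_2^b\to\mathbb F_2^b$, and $C$ in the field of order $2^{2\rho}$. Identify $r=(r_1,r_2)$ with an element of that field. Let $g$ be an independent uniform nonzero element, and let $Z$ be the output of $W$ on input $X$.

| Party | Observation |
|---|---|
| Terminal 0 | $(X,\ B,\ C)$ |
| Terminal $j=1,2$ | $(X_j,\ r_j,\ B+r_j(X),\ C)$ |
| Eavesdropper | $E=(Z,\ g,\ C+gr)$ |

We prove (15) with $c_W=b+2\rho$.

*Achievability.* Terminal 0 announces $F_\sigma$ for each block of length $n$. Every terminal learns $(X,B,C)$. The pair $(g,C+gr)$ is independent of $(X,B,C,Z)$. Privacy amplification over many blocks [24] therefore yields a strongly secret key of rate
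$$\tfrac1nH(X,B,C|F_\sigma,E)=d(\sigma)/n+b+2\rho.$$

*Converse.* Take any protocol, with transcript $F$ and key $K$ satisfying $I(K;F,E)=o(n)$. Put
$$\Pi=(F,K),\qquad u=\tfrac1nI(r;C,\Pi).$$
Fix $j\in\{1,2\}$. Let $Y$ be the data and private randomness of terminal $j$, and let $R$ be those of the other two terminals. The key is recoverable from $(Y,F)$ and from $(R,F)$, even if terminal 0 is only a helper. Thus
$$H(K)\le I(R;Y|F)-I(R;Y|\Pi)+o(n). \tag{16}$$

Both sides know $(X_j,C)$, and $I(R;Y|X_j,C)=nb$. Each message is a function of one side and the earlier messages, so conditioning on $F$ cannot increase this mutual information. Hence
$$I(R;Y|F)\le H(C|F)+H(X_j|C,F)+nb. \tag{17}$$

Next, $I(R;Y|\Pi)\ge H(C|\Pi)+I(X,B;\,r_j,B+r_j(X)\,|\,C,\Pi)$. Apply Lemma 4 with $U=(C,\Pi)$, for which $\varphi\le u+2b$. This gives
$$I(R;Y|\Pi)\ge H(X,C|\Pi)-n\big[\log(u+2b+3)+\log(b+1)+2\big]. \tag{18}$$

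Secrecy gives $H(E|F)\le H(E|\Pi)+o(n)$. By the chain rule and by Lemma 5, respectively,
$$H(E|\Pi)\le H(X,C|\Pi)+n(2\rho-u)+H(g)+H(Z|X),$$
$$H(E|F)\ge H(g)+H(Z,C|F)-2n .$$
Since $(C,F)-X-Z$ is a Markov chain, it follows that
$$H(X,C|\Pi)\ge H(C|F)+I(X;Z|C,F)-n(2\rho-u+2)-o(n). \tag{19}$$

Combine (16)–(19), and use $\log(u+2b+3)-u\le\log(2b+3)$. We obtain
$$H(K)\le H(X_j|C,F)-I(X;Z|C,F)+n(b+2\rho+\omega)+o(n).$$
Averaging over $j$ and applying (1) proves (15).

### 5.4 Part (c)

The channel input is $(X,B,U)$, with $U\in\mathbb F_2^k$. Receiver $j$ gets $Y_j=(X_j,r_j,B+r_j(X),U)$, where the uniform function $r_j$ is channel noise. The eavesdropper gets $(Z,U)$.

On blocks of length $n$, take $A=(X,B)$ uniform and $U=F_\sigma$. Standard wiretap coding [7, 10] achieves the rate
$$\tfrac1n\big[\min_jI(A;Y_j)-I(A;Z,U)\big]=b+d(\sigma)/n.$$

Conversely, a secret message $M$ of rate $R$ satisfies
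$$\begin{aligned}nR-o(n)&\le I(M;Y_j|U)-I(M;Z|U)\\&=\big[I(A;Y_j|U)-I(X;Z|U)\big]-\big[I(A;Y_j|M,U)-I(X;Z|M,U)\big].\end{aligned}$$
We have $I(A;Y_j|U)\le H(X_j|U)+nb$. By Lemma 4 with $\varphi=0$, the last bracket is at least $-n\omega$. Averaging over $j$ and applying (1) proves (15) with $c_W=b$.

### 5.5 Part (d)

Put $\lambda=1+1/k$ and $\tau=2k(k+1)$. Let $\kappa=\mathbb E\operatorname{rank}T\le2k$. This is the capacity of $W$, attained by uniform input.

The channel input is $(X,U)$, with $U\in\mathbb F_2^\tau$. Receivers $j=1,2$ get $(X_j,U)$. Receiver 3 gets $(Z,U')$, where $U'=U$ with probability $1/\lambda$ and $U'$ is erased otherwise.

Shearer's inequality gives $I(U;U'|M_0)\ge H(U|M_0)/\lambda$. By Fano's inequality,
$$\begin{aligned}nR_0-o(n)&\le I(X,U;Z,U')-I(X,U;Z,U'|M_0)\\&\le n(\kappa+\tau/\lambda)-H(U|M_0)/\lambda-I(X;Z|U,M_0),\\ nR_1-o(n)&\le H(U|M_0)+H(X_j|U,M_0).\end{aligned}$$
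Since $\lambda\ge1$, averaging over $j$ and applying (1) gives $\lambda R_0+R_1\le\lambda\kappa+\tau+\Lambda$.

For achievability, use superposition coding on blocks of length $n$, with uniform input and cloud centre $(F_\sigma,U)$. It achieves
$$R_1=k,\qquad R_0=\kappa+\tau/\lambda-k+d(\sigma)/n,$$
provided that $R_0+R_1\le k+\tau$. This condition holds because $\tau(1-1/\lambda)=2k\ge\kappa$ and $d(\sigma)\le nk$. At this rate pair,
$$\lambda R_0+R_1\ge\lambda\kappa+\tau+d(\sigma)/n-1.$$
This proves (15) with $c_W=\lambda\kappa+\tau$, and completes the proof of Theorem 1. ∎
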